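# Forbidden intersections without prime powers, and the Frankl–Füredi conjecture on sunflowers

Claude

*Autonomous unpublished manuscript*

**Abstract.** How large can a family of $k$-subsets of $[n]$ be if no two members meet in exactly $t$ points? For $k\le 2t+1$, the leading constant in this problem of Erdős and Sós was known only under arithmetic conditions on $k-t$. We determine it whenever $k\ge 256^{k-t}$, so for every value of $k-t$ and all but finitely many $k$. Our bound holds for all $n$, and equality characterises Steiner systems. We also study the more general Duke–Erdős problem, which forbids a sunflower with $s$ petals and a kernel of size $t$. We solve it asymptotically, for all $s$, when $k-t=2$ and when $k=2t+2$. This completes the $4$-uniform case and disproves a 1987 conjecture of Frankl and Füredi.

## 1. Introduction

An *$s$-sunflower* with *kernel* $T$ consists of $s$ distinct sets whose pairwise intersections all equal $T$. Call a family *$(s,t)$-free* if it has no $s$-sunflower with a kernel of size $t$. Duke and Erdős [7] asked for the largest size $f(n,k,t,s)$ of an $(s,t)$-free family in $\binom{[n]}k$. The case $s=2$ is the Erdős–Sós forbidden intersection problem.

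Throughout, $s\ge2$, $1\le t<k$ and $p=k-t$. Asymptotic notation refers to fixed $k,t,s$. All families are finite, and $\partial\mathcal F$ is the family of $t$-sets contained in members of $\mathcal F$. We write $A+x$ and $A-x$ for adding and removing a point.

There are two classical constructions.

**(I)** Let $\mathcal T$ be a largest $(t+1)$-uniform family with no $s$-sunflower, and write $\phi(t+1,s)=|\mathcal T|$. Take all $k$-sets whose intersection with $\bigcup\mathcal T$ belongs to $\mathcal T$. This gives $\phi(t+1,s)\binom n{k-t-1}+O(n^{k-t-2})$ sets.

**(II)** Take blocks of size $t+sp-1$ that pairwise meet in fewer than $t$ points, and take all $k$-subsets of the blocks. By Rödl's theorem [17], this gives
$$(1+o(1))\,\frac{\binom{sp-1}{p}}{\binom kp}\binom nt$$
sets.

Frankl and Füredi [10] conjectured that (I) is asymptotically optimal for $k\ge2t+1$, and (II) for $k\le 2t$.

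### Previous results

* The order of magnitude of $f$ is $n^{\max(t,k-t-1)}$ [9, 10]. Its dependence on $s$ is known up to a factor depending on $k$. This is due to Bucić, Draganić, Sudakov and Tran [5] for $k=4$, and to Bradač, Bucić and Sudakov [4] in general.
* Frankl and Füredi proved their conjecture for $k\ge2t+3$ [10], and for $s=2$, $k\ge 2t+2$ [9]. Kupavskii and Noskov [16] obtained extensions and exact results, again for $k\ge 2t+3$. Chung and Frankl [6] solved the case $(k,t)=(3,1)$.
* For $s=2$ and $k\le2t+1$, Frankl [8] proved inequality (2) below when $p$ is prime. The linear-algebraic method extends to prime powers; see [9]. Janzer, Jin, Sudakov and Wu [14] note that there has been no improvement in this range since [9]. The recent paper [2] records that the leading constant is still open in general.

### New results

Our main theorem has no arithmetic hypothesis.

**Theorem 1.** *Let $p=k-t\ge2$ and $k\ge 256^p$. If no two members of a $k$-uniform family $\mathcal F$ meet in exactly $t$ points, then*
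$$\binom kp|\mathcal F|\le\binom{2p-1}p|\partial\mathcal F|.\tag{1}$$
*Equality holds if and only if $\mathcal F$ consists of all $k$-subsets of some $(k+p-1)$-sets that pairwise meet in fewer than $t$ points. Consequently, for every $n\ge k$,*
$$f(n,k,t,2)\le\frac{\binom{2p-1}p}{\binom kp}\binom nt,\tag{2}$$
*with equality if and only if a Steiner system $S(t,2k-t-1,n)$ exists.*

By (II), the bound (2) is asymptotically sharp. By Keevash's theorem [15], it is attained for all large $n$ satisfying the divisibility conditions for this Steiner system.

The second theorem solves the problem for petals of size two.

**Theorem 2.** *Let $k\ge4$ and $t=k-2$. Put*
$$c(k,s)=\begin{cases}s(s-1)/3&\text{if $k=4$ and $s$ is odd,}\\[2pt] \binom{2s-1}2\big/\binom k2&\text{otherwise.}\end{cases}$$
*Every $(s,t)$-free $k$-uniform family satisfies $|\mathcal F|\le c(k,s)|\partial\mathcal F|$, and*
$$f(n,k,k-2,s)=(c(k,s)+o(1))\binom n{k-2}.$$

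Thus, for petals of size two, the Frankl–Füredi conjecture fails exactly when $k=4$ and $s$ is odd. For example, $c(4,3)=2$, whereas (II) gives $5/3$. Proposition 9 shows that for $k=2t$ and every $s\ge3$, the conjecture fails by a factor exponential in $t$.

The third theorem covers the whole range in which $n^{k-t-1}$ dominates $n^t$. Its new case is $k=2t+2$, $s\ge 3$.

**Theorem 3.** *If $k\ge2t+2$, then*
$$f(n,k,t,s)=\phi(t+1,s)\binom n{k-t-1}+O(n^{k-t-2}).$$

Abbott, Hanson and Sauer [1] showed that $\phi(2,s)$ is $s(s-1)$ for odd $s$ and $s(s-\frac32)$ for even $s$. For $k=4$, kernels of size $0$ and $3$ are classical. Theorems 2 and 3 therefore complete the asymptotic determination of the Turán numbers of $4$-uniform sunflowers.

We do not settle the remaining cases with $k\le 2t+1$. In particular, we do not prove (2) for $2p-1\le k<256^p$ when $p$ is not a prime power.

### Method

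Our starting point is the weight method of Chung and Frankl [6], in the form used by Zhu, Chen, Gerbner, Győri and Hama Karim [18] to count triangles in graphs with no friendship subgraph. One separates heavy from light configurations and bounds the weight carried by each link. Every non-extremal link incurs a definite loss, so most links of an extremal object are extremal.

Theorem 2 uses the same heavy, medium and light classes and the Tutte–Berge formula, with new weights. Theorem 1 follows the same plan. Its links are hypergraphs, so we replace the Tutte–Berge formula by a new notion of heaviness (Lemmas 4 and 5). Theorem 3 combines charging to subsets with the delta-system method.

## 2. Proof of Theorem 1

Let $\mathcal F$ be as in the theorem, so $|e\setminus f|\ne p$ for all $e,f\in\mathcal F$. Put $K=\binom{2p-1}p\le4^{p-1}$.

### 2.1 Exceptional points

Let $V$ be a set of size $k-d+1$, where $1\le d\le p-1$. For a $d$-set $Z$ disjoint from $V$ and for $1\le i\le p-d$, put
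$$\mathcal F(V,Z,i)=\{f\in\mathcal F:\ |V\setminus f|=i,\ f\cap Z=\emptyset\}.$$
Call $z\in V$ *exceptional for $V$* if, for some such $Z$ and $i$, the family $\mathcal F(V,Z,i)$ is nonempty and none of its members contains $z$.

**Lemma 4.** *At most $M:=p^24^p/8$ points are exceptional for $V$.*

*Proof.* We use a random colouring, as in standard proofs of Bollobás-type set-pair inequalities. Fix $i$. For each $z$ that is exceptional with this value of $i$, choose a witnessing set $Z_z$ and a member $f_z\in\mathcal F(V,Z_z,i)$. The sets $Z_z$ and $f_z\setminus V$ are disjoint. Their sizes are $d\le p-1$ and $d+i-1\le p-1$.

Colour the points outside $V$ red or blue, uniformly and independently. Call $z$ *lucky* if $f_z\setminus V$ is red and $Z_z$ is blue. This has probability at least $4^{-(p-1)}$.

If $z$ and $z'$ are lucky, possibly equal, then $f_z\in\mathcal F(V,Z_{z'},i)$. Hence $z'\in V\setminus f_z$. So at most $i$ points are lucky in any colouring. Taking expectations, at most $i4^{p-1}$ points are exceptional with this $i$. Summing over $i\le p-1$ proves the lemma. ∎

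Let $e\in\mathcal F$ and $Z\subset e$, with $1\le|Z|\le p-1$. Define $B(e,Z)$ to be the set of points $z\notin e$ such that

* $z$ lies in some $e'\in\mathcal F$ with $e\setminus e'=Z$, and
* $z$ is not exceptional for $(e\setminus Z)+z$.

**Lemma 5.** $|B(e,Z)|\le p-1$.

*Proof.* Assume $B(e,Z)\neq\emptyset$. Then some $f\in\mathcal F$ satisfies $f\cap Z=\emptyset$ and $|e\setminus f|\le p$. Choose such an $f$ with $|e\setminus f|$ maximum. By the hypothesis on $\mathcal F$, we have $|e\setminus f|\le p-1$.

Put $d=|Z|$, $U=e\setminus Z$ and $i=|U\setminus f|+1$. Then $d+i=|e\setminus f|+1\le p$.

Take any $z\notin e\cup f$ and put $V=U+z$. Then $f\in\mathcal F(V,Z,i)$. If some $f'\in\mathcal F(V,Z,i)$ contained $z$, we would have $|e\setminus f'|=d+i$, contrary to the choice of $f$. So $z$ is exceptional for $V$.

It follows that $B(e,Z)\subseteq f\setminus e$, which has at most $p-1$ points. ∎

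### 2.2 Light links

A *pair* is $(e,R)$ with $e\in\mathcal F$ and $R\in\binom ep$. Call it *heavy* if there are $Y\subset R$ with $|Y|\le p-2$ and $z\in R\setminus Y$ such that $z$ is exceptional for $e\setminus Y$. Otherwise call it *light*.

Fix $e$ and choose $R$ uniformly. By Lemma 4, the probability that $(e,R)$ is heavy is at most
$$\sum_{j=0}^{p-2}\binom pj(p-j)\frac M{k-j}\le\frac{p2^pM}k\le\eta:=\frac{16^p}{2k}.\tag{3}$$
The last step uses $p^3\le4\cdot2^p$.

For $T\in\partial\mathcal F$, define the *light link*
$$L(T)=\{R:\ (e,R)\text{ is a light pair with }e\setminus R=T\}.$$
It is an intersecting family of $p$-sets.

**Lemma 6.** *We have $|L(T)|\le K$. If equality holds, then $L(T)$ consists of all $p$-subsets of a $(2p-1)$-set.*

*Proof.* Write $L=L(T)$. Fix $R_0\in L$ and put $e_0=T\cup R_0$. Let $R\in L$ be another member, and put $Z=R_0\setminus R$. Then $1\le|Z|\le p-1$.

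For $z\in R\setminus R_0$ and $Y=(R\setminus R_0)-z$, we have $(e_0\setminus Z)+z=(T\cup R)\setminus Y$. Since $(T\cup R,R)$ is light, $z$ is not exceptional for this set. Hence
$$R\setminus R_0\subseteq B(e_0,R_0\setminus R).\tag{4}$$
Lemma 5 now gives
$$|L|\le\sum_{d=0}^{p-1}\binom pd\binom{p-1}d=K.$$

Suppose equality holds. Then for every $R_0\in L$ and every proper subset $Z$ of $R_0$, exactly $\binom{p-1}{|Z|}$ members $R$ satisfy $R_0\setminus R=Z$. Taking $|Z|=1$, each $(p-1)$-subset of a member of $L$ lies in exactly $p$ members.

Fix $R_0\in L$. Taking $|Z|=p-1$, some member of $L$ contains a $(p-1)$-set $B$ disjoint from $R_0$. The $p$ members containing $B$ all meet $R_0$, so they are the sets $B+y$ with $y\in R_0$.

A member $R_0-y+z$ with $z\notin R_0$ must meet $B+y$, so $z\in B$. For each $y\in R_0$ there are $p-1$ such members. Hence all the sets $R_0-y+z$ with $y\in R_0$ and $z\in B$ lie in $L$.

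Put $Q(R_0)=R_0\cup B$. For every $y\in R_0$, this is the union of the members containing $R_0-y$. Thus two members sharing $p-1$ points have the same set $Q$. Every $p$-subset of $Q(R_0)$ can be reached from $R_0$ by exchanging one point at a time. So $L$ contains all $K$ of them. ∎

### 2.3 Finding an almost complete block

Put $N=k+p-1$ and
$$\Delta(\mathcal F)=K|\partial\mathcal F|-\binom kp|\mathcal F|.$$

**Lemma 7.** *If $\mathcal F\ne\emptyset$ and $\Delta(\mathcal F)\le0$, there is an $N$-set $S$ such that the proportion $\delta$ of its $k$-subsets that are not in $\mathcal F$ satisfies $\delta\le4^{-p-1}$.*

*Proof.* Let $P=\binom kp|\mathcal F|$ be the number of pairs. Call $T$ *full* if $|L(T)|=K$, and let $a$ be the number of full sets. Counting light pairs with (3) and Lemma 6,
$$(1-\eta)P\le(K-1)|\partial\mathcal F|+a\le(1-1/K)P+a.$$
Therefore $Ka\ge(1-K\eta)P$.

Call a pair $(e,R)$ *perfect* if it is light and $e\setminus R$ is full. There are $Ka$ perfect pairs. By averaging, there are $e\in\mathcal F$ and $x\in e$ such that $(e,R)$ is perfect for a proportion at least $1-K\eta$ of the $p$-sets $R$ with $x\in R\subset e$.

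For each such $R$, Lemma 6 gives $L(e\setminus R)=\binom{R\cup B_R}p$, where $B_R$ is a $(p-1)$-set disjoint from $e$. Applying (4) to the members $R-x+z$ gives $B_R\subseteq B(e,\{x\})$. By Lemma 5, all the sets $B_R$ equal $B:=B(e,\{x\})$.

Put $S=e\cup B$. If $(e,Z+x)$ is perfect, where $Z\in\binom{e-x}{p-1}$, then $B+x\in L(e\setminus(Z+x))$. Hence $S\setminus Z\in\mathcal F$.

A random $(p-1)$-subset of $S$ meets $B+x$ with probability at most $p^2/k$. Therefore
$$\delta\le K\eta+\frac{p^2}k\le\frac{64^p}{8k}+\frac{p^2}k\le4^{-p-1}.\qquad∎$$

### 2.4 Removing the block

We prove (1), together with the necessity of the equality condition, by induction on $|\mathcal F|$. There is nothing to prove if $\mathcal F=\emptyset$ or $\Delta(\mathcal F)>0$. Otherwise take $S$ and $\delta$ from Lemma 7, and put $\mathcal F'=\mathcal F\setminus\binom Sk$.

Call $T\in\binom St$ *private* if $T\in\partial\mathcal F\setminus\partial\mathcal F'$.

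**Claim.** *The proportion of $t$-subsets of $S$ that are not private is at most $\delta/2$.*

*Proof.* Call $Z\in\binom S{p-1}$ *missing* if $S\setminus Z\notin\mathcal F$. For $0\le j\le p-1$, call $J\in\binom Sj$ *poor* if at least half of the $(p-1)$-subsets of $S$ containing $J$ are missing. By Markov's inequality, the proportion of poor $j$-sets is at most $2\delta$. In particular, the empty set is not poor.

Suppose $T$ is not private. We show that the $(2p-1)$-set $S\setminus T$ contains, for some $1\le j\le p-1$, a $(p+j)$-set $Y$ all of whose $j$-subsets are poor.

If $T\notin\partial\mathcal F$, take $Y=S\setminus T$ and $j=p-1$.

Otherwise $T\subset f$ for some $f\in\mathcal F'$. Take $Y=S\setminus f$. Since $f\not\subseteq S$, we have $|Y|=p+j$ with $0\le j\le p-1$. If $Z\in\binom S{p-1}$ and $|Z\cap Y|=j$, then
$$|(S\setminus Z)\cap f|=N-|Y\cup Z|=N-(2p-1)=t,$$
so $Z$ is missing. For $J\in\binom Yj$, a random $(p-1)$-subset of $S$ containing $J$ meets $Y\setminus J$ with probability at most $p^2/k\le\frac12$. Hence $J$ is poor. This also rules out $j=0$.

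It remains to count. A uniformly random ordered pair of disjoint $j$-subsets of $S$ consists of two poor sets with probability at most
$$(2\delta)^2\binom Nj\Big/\binom{N-j}j\le8\delta^2.$$
Since $2j\le p+j$, the proportion of $(p+j)$-sets all of whose $j$-subsets are poor is also at most $8\delta^2$. So the proportion of non-private sets is at most
$$8\delta^2\sum_{j=1}^{p-1}\binom{2p-1}{p+j}\le2\cdot4^p\delta^2\le\frac\delta2.\qquad∎$$

Double counting gives $K\binom Nt=\binom kp\binom Nk$. By the claim,
$$\Delta(\mathcal F)-\Delta(\mathcal F')\ge\Big(1-\frac\delta2\Big)K\binom Nt-(1-\delta)\binom kp\binom Nk=\frac\delta2K\binom Nt.$$
By induction $\Delta(\mathcal F')\ge0$, while $\Delta(\mathcal F)\le0$. Hence $\Delta(\mathcal F)=\Delta(\mathcal F')=0$ and $\delta=0$. This proves (1).

It also shows that $\binom Sk\subseteq\mathcal F$ and that every $t$-subset of $S$ is private. By induction, $\mathcal F'$ has the stated block structure, and each of its blocks meets $S$ in fewer than $t$ points. So $\mathcal F$ has this structure too.

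Conversely, such families attain equality, by the double-counting identity. The assertions about (2) follow from $|\partial\mathcal F|\le\binom nt$. ∎

## 3. Proof of Theorem 2

### 3.1 A weighted matching lemma

Call a vertex of a graph *light* (L) if its degree is at most $s-1$, *medium* (M) if its degree is between $s$ and $2s-2$, and *heavy* (H) otherwise. Weight each edge according to the types of its ends:

| LL | LM | MM | LH | MH | HH |
|---|---|---|---|---|---|
| $\alpha$ | $1$ | $1$ | $0$ | $\beta$ | $\gamma$ |

Let $w(G)$ be the total weight.

**Lemma 8.** *Suppose that $1\le\alpha,\beta\le2$, $\gamma\ge4$ and $(\gamma/2-2)(s-2)\le3-\beta$. Let $G$ have no matching of size $s$. Then either $w(G)\le(s-1)(2s-1)$, or $s$ is odd and $w(G)\le\alpha s(s-1)$.*

*Proof.* By the Tutte–Berge formula [3], there is a vertex set $X$, of size $x$ say, such that
$$x+\sum_Ca_C\le s-1.\tag{5}$$
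Here $C$ runs over the components of $G-X$, and $a_C=\lfloor|C|/2\rfloor$.

A vertex of $C$ has degree at most $x+2a_C\le2s-2$, so all heavy vertices lie in $X$. If $C$ contains a medium vertex, then $x+2a_C\ge s$. By (5), at most one component does so. Hence at most $2s-1-2x$ medium vertices lie outside $X$.

Distribute the weight of each edge between its ends as follows.

* An edge from a heavy vertex to a medium vertex outside $X$ gives $\beta-1$ to the heavy end and $1$ to the medium end.
* An edge from a heavy vertex to a non-heavy vertex of $X$ gives everything to the heavy end.
* An edge from a non-heavy vertex of $X$ to a vertex outside $X$ gives everything to its end in $X$.
* Every other edge is split equally.

*Each vertex of $X$ receives at most $2s-2$.* A light vertex receives at most $2$ per edge, and a medium vertex at most $1$ per edge. A heavy vertex receives at most
$$\frac\gamma2(x-1)+(\beta-1)(2s-1-2x)\le\big[2(x-1)+3-\beta\big]+\big[(2s-2-2x)+\beta-1\big]=2s-2.$$

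*Each vertex of a component $C$ receives at most $s-1$.* A light vertex receives at most $\min(s-1,|C|-1)$. A medium vertex receives at most $(|C|-1)/2+x\le s-1$.

Thus $C$ receives at most $(s-1)|C|\le(2s-2)a_C+(s-1)$. Call $C$ *excessive* if it receives more than $(2s-2)a_C$. If at most one component is excessive, then (5) gives
$$w(G)\le(2s-2)(s-1)+(s-1)=(s-1)(2s-1).$$

An excessive component has odd order. If all its vertices are light, it receives at most $|C|(|C|-1)=2a_C|C|$. In that case $|C|\ge s$, so $a_C\ge(s-1)/2$. If it contains a medium vertex, then $x+a_C\ge s/2$.

Suppose two components are excessive. By (5), both have only light vertices and have order exactly $s$. Moreover $X=\emptyset$, and all other components are single vertices. So $s$ is odd and $w(G)\le2\alpha\binom s2$. ∎

### 3.2 The upper bound

For $T\in\partial\mathcal F$, let $G_T$ be the graph with edges $e\setminus T$, where $T\subset e\in\mathcal F$. It has no matching of size $s$. The degree of $v$ in $G_T$ is the number of members containing $T+v$. Classify the $(k-1)$-sets as light, medium or heavy by this number.

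Suppose $e\in\mathcal F$ has $l$ light, $m$ medium and $h$ heavy $(k-1)$-subsets. Pairs of these subsets correspond, by intersection, to the $t$-subsets $T$ of $e$. So the total weight of the edges $e\setminus T$ in the graphs $G_T$ is $\binom k2+E$, where
$$E=(\alpha-1)\binom l2+(\beta-1)mh+(\gamma-1)\binom h2-lh.$$
If $E\ge0$ whenever $l+m+h=k$, then
$$\binom k2|\mathcal F|\le\sum_{T\in\partial\mathcal F}w(G_T).\tag{6}$$

For $k\le5$ and weights as in Lemma 8, the inequality $E\ge0$ is immediate if $h=0$, if $h\ge3$, or if $h=2$ and $l\le1$. We check the other cases.

**The case $k=4$.** Take $(\alpha,\beta,\gamma)=(2,2,4)$. If $h=1$, then $E=(l-2)(l-3)/2\ge0$. If $h=l=2$, then $E=0$. Lemma 8 and (6) give $6|\mathcal F|\le\binom{2s-1}2|\partial\mathcal F|$ for even $s$, and $6|\mathcal F|\le2s(s-1)|\partial\mathcal F|$ for odd $s$.

**The case $k=5$, $s$ odd.** Put $\theta=1/s\le1/3$, and take
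$$\alpha=2-\theta,\qquad\beta=\tfrac32(1+\theta),\qquad\gamma=4+3\theta.$$
Lemma 8 applies, since $(\gamma/2-2)(s-2)=\frac32-3\theta\le3-\beta$. Both of its bounds now equal $\binom{2s-1}2$.

For $h=1$ and $l=0,1,2,3,4$, the values of $E$ are
$$2+6\theta,\quad\frac{1+9\theta}2,\quad2\theta,\quad\frac{1-3\theta}2,\quad2-6\theta.$$
For $h=2$ and $l=2,3$, they are $1+5\theta$ and $0$. All are nonnegative, so (6) gives the required bound.

**The remaining cases.** We use induction on $k$, starting from $k=4$ for even $s$ and from $k=5$ for odd $s$. For each point $v$, the family $\{e-v:v\in e\in\mathcal F\}$ is $(s,k-3)$-free. Applying the inductive bound and summing over $v$ gives
$$k\binom{k-1}2|\mathcal F|\le(k-2)\binom{2s-1}2|\partial\mathcal F|.$$
Dividing by $k-2$ finishes the upper bound.

### 3.3 Constructions

For every fixed nonempty $(s,t)$-free $k$-uniform family $\mathcal F_0$,
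$$f(n,k,t,s)\ge\Big(\frac{|\mathcal F_0|}{|\partial\mathcal F_0|}-o(1)\Big)\binom nt.\tag{7}$$
Indeed, edge-disjoint copies of any fixed $t$-uniform hypergraph can cover all but $o(n^t)$ members of $\binom{[n]}t$ [12, 17]. Apply this to $\partial\mathcal F_0$, and place a copy of $\mathcal F_0$ on each copy. All members containing a given $t$-set then belong to one copy, so the union is $(s,t)$-free.

Construction (II) gives the lower bound in Theorem 2 unless $k=4$ and $s$ is odd. In that case, take an $(s+1)\times(s+1)$ grid and a disjoint set $W$. A *line* is a row or a column. Let $\mathcal F_0$ consist of all sets formed by three points of a line and one point of $W$.

There are two kinds of nonempty links of pairs.

* Two points of a line have a bipartite link with one side of size $s-1$.
* A grid point and a point of $W$ have as their link two disjoint copies of $K_s$.

Since $s$ is odd, neither link has a matching of size $s$. Moreover,
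$$|\mathcal F_0|=2(s+1)\binom{s+1}3|W|,\qquad|\partial\mathcal F_0|=(s+1)^2|W|+2(s+1)\binom{s+1}2.$$
The ratio tends to $s(s-1)/3$ as $|W|\to\infty$. By (7), Theorem 2 follows. ∎

**Proposition 9.** *For $s\ge3$ and $t\ge2$,*
$$f(n,2t,t,s)\ge\Big(\frac{(s-1)^t}{t+1}-o(1)\Big)\binom nt.$$
*This constant is at least $\dfrac{(32/27)^t}{(t+1)(2t+1)}$ times the constant in (II).*

*Proof.* Take $t+1$ disjoint parts of size $s-1$ and a further disjoint set $W$. Let $\mathcal F_0$ consist of all sets with one point in each part and $t-1$ points in $W$. A kernel of size $t$ misses some part, and $s$ petals would need $s$ distinct points in that part. So $\mathcal F_0$ is $(s,t)$-free.

As $|W|\to\infty$,
$$|\mathcal F_0|=(s-1)^{t+1}\binom{|W|}{t-1},\qquad|\partial\mathcal F_0|\sim(t+1)(s-1)\binom{|W|}{t-1}.$$
Now apply (7). For the comparison, use $\binom{2t}t\ge4^t/(2t+1)$ and
$$\binom{st-1}t\le\Big(\frac{s^s}{(s-1)^{s-1}}\Big)^t\le\Big(\frac{27}8(s-1)\Big)^t.\qquad∎$$

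## 4. Proof of Theorem 3

We use two published results.

**Frankl–Katona theorem** ([11]; see also [4]). *Among any $t+1$ subsets of a $t$-set, not necessarily distinct, there are $j\ge1$ whose intersection has size exactly $j-1$.*

**Füredi's theorem** ([13]). *For all $u,s$ there is $c>0$ with the following property. Every $u$-uniform family $\mathcal A$ has a subfamily $\mathcal A^*$ with $|\mathcal A^*|\ge c|\mathcal A|$ such that, for each $A\in\mathcal A^*$, the family $\{A\cap A':A'\in\mathcal A^*,\ A'\ne A\}$ is closed under intersection and consists of kernels of $s$-sunflowers in $\mathcal A^*$.*

The next lemma and Step 1 follow arguments in [4, 9]. The new point is Step 2, which applies Füredi's theorem to a family of whole sunflowers.

**Lemma 10.** *Let $D\subseteq W$, with $|D|\ge t+1$ and $|W\setminus D|\le t$. For each $d\in D$, let $H_d$ be a set with $H_d\cap D=D-d$. Then $|W\cap\bigcap_{d\in J}H_d|=t$ for some nonempty $J\subseteq D$.*

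*Proof.* Choose $D'\in\binom D{t+1}$. Let $W'$ be the set of points of $W\setminus D$ that lie in $H_d$ for every $d\in D\setminus D'$. Apply the Frankl–Katona theorem to the sets $W'\cap H_d$ with $d\in D'$. It gives a nonempty $J'\subseteq D'$ for which the corresponding intersection has size $|J'|-1$.

For $J=J'\cup(D\setminus D')$, the intersection in the statement has size $(t+1-|J'|)+(|J'|-1)=t$. ∎

Construction (I) gives the lower bound in Theorem 3. For the upper bound, let $\mathcal F\subseteq\binom{[n]}k$ be $(s,t)$-free, and put $\ell=k-t-1\ge t+1$.

**Step 1: charge each member to an $\ell$-subset.** For each $t$-set $T$, let $\Phi(T)$ be the union of a maximal matching in $\{e\setminus T:T\subset e\in\mathcal F\}$. Then $\Phi(T)$ is disjoint from $T$, has size at most $sk$, and meets every member containing $T$.

Fix $e\in\mathcal F$. Call $H\subseteq e$ *closed* if $\Phi(T)\cap e\subseteq H$ for every $T\in\binom Ht$. Intersections of closed sets are closed, and no $t$-set is closed.

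Let $D$ be a minimal subset of $e$ that lies in no closed set other than $e$. For each $d\in D$, minimality gives a closed set $H_d$ with $H_d\cap D=D-d$. If $|D|>\ell$, then Lemma 10 with $W=e$ gives a closed $t$-set, a contradiction. So $|D|\le\ell$. Charge $e$ to one of its $\ell$-subsets containing $D$.

Starting from that $\ell$-set, we can build $e$ by adding points one at a time, each lying in $\Phi(T)$ for some $t$-subset $T$ of the current set. Hence each $\ell$-set is charged $O(1)$ times.

Call an $\ell$-set *crowded* if it is charged more than $\phi(t+1,s)$ times. It suffices to show that there are $O(n^{\ell-1})$ crowded sets.

**Step 2: few sets are crowded.** Let $D$ be crowded. By the definition of $\phi$, some $s$ members charged to $D$ form a sunflower. Its kernel $W$ contains $D$, and $|W\setminus D|\le t$. Choose one such sunflower for each crowded set. Losing a constant factor, keep only those with one fixed kernel size.

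The unions of these sunflowers all have the same size $u\le sk$. List the points of each union in order: first $D$, then $W\setminus D$, then the petals one after another. Colour $[n]$ randomly with $u$ colours. For some colouring, a proportion at least $u^{-u}$ of the lists have their $i$th point coloured $i$ for every $i$. Let $\mathcal A$ be the family of the corresponding unions.

There are now fixed colour sets $I_D\subseteq I_W$ and $I_1,\dots,I_s$, with $I_i\cap I_j=I_W$ for $i\ne j$. In each $A\in\mathcal A$, they pick out the crowded set $D(A)$, the kernel $W(A)$, and the $s$ members of $\mathcal F$. The members of $\mathcal A$ correspond bijectively to the retained crowded sets.

Apply Füredi's theorem to $\mathcal A$. It is enough to prove $|\mathcal A^*|\le\binom n{\ell-1}$, so suppose otherwise.

At most $\binom n{\ell-1}$ members $A\in\mathcal A^*$ have an $(\ell-1)$-subset of $D(A)$ that lies in no other member of $\mathcal A^*$. Choose an $A$ with no such subset. For each $d\in D(A)$, choose $A_d\in\mathcal A^*$, different from $A$, that contains $D(A)-d$. Then $d\notin A_d$, since otherwise the colouring would give $D(A_d)=D(A)$.

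Apply Lemma 10 to $D(A)\subseteq W(A)$ and the sets $H_d=A\cap A_d$. It gives an intersection $H$ of some of the $H_d$ with $|H\cap W(A)|=t$. By Füredi's theorem, $H$ is the kernel of a sunflower $A^1,\dots,A^s$ in $\mathcal A^*$.

Let $e_i\in\mathcal F$ consist of the points of $A^i$ with colours in $I_i$. For $i\ne j$, the set $e_i\cap e_j$ consists of the points of $H$ with colours in $I_W$, so it equals $H\cap W(A)$. Thus $e_1,\dots,e_s$ form a sunflower in $\mathcal F$ with a kernel of size $t$. This contradiction proves Theorem 3. ∎
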